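\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Th]{Remark}
\newtheorem{Ex}[Th]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\ep}{\varepsilon}
\newcommand{\id}{\mathrm{id}}

\title[A sharp $h$-principle for positive contact isotopies]{A sharp $h$-principle for positive contact isotopies, and contact fibrations over surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that on a non-orderable closed contact manifold the rigidity of positive paths of contactomorphisms ends at one finite scale $\mu$, which depends only on the contact form. Above $\mu$, positive paths satisfy a parametric $h$-principle, and no smaller constant has this property. The number $\mu$ is the mountain pass height, in the sense of Eliashberg--Kim--Polterovich, of every contractible positive loop. We bound $\mu$ from below for Liouville fillable and for overtwisted manifolds, and compute it for a class of star-shaped hypersurfaces. As an application, every bundle over a closed oriented surface with non-orderable fibre carries, up to isotopy, exactly one compatible contact structure in which a fibre has a neighbourhood of size greater than $\mu$.
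\end{abstract}

\maketitle

\section{Introduction}

Let $(M^{2n-1},\xi=\ker\alpha)$, $n\geq2$, be a closed connected co-oriented contact manifold. A \emph{path} is a smooth contact isotopy $\phi=\{\phi_t\}_{t\in[0,1]}$ with $\phi_0=\id$. Its Hamiltonian $h=h^\phi$ is defined by
\[ h_t\circ\phi_t=\alpha(\dot\phi_t). \]
The path is \emph{positive} if $h>0$. Families of paths are continuous in the $C^\infty$ topology, and homotopies always fix the end points. A homotopy through positive paths is called a \emph{positive homotopy}. A \emph{loop} is a path that extends to a smooth $1$-periodic isotopy. The manifold $M$ is \emph{non-orderable} if it admits a contractible positive loop \cite{EP}. We write $R_t$ for the Reeb flow and $\rho^D$ for the path $t\mapsto R_{Dt}$, whose Hamiltonian is the constant $D$.

\medskip

Contractible positive loops are a sign of flexibility, but they have a rigidity of their own. Uljarevi\'c and Zhang \cite[Theorem 1.4]{UZ} used contact Floer homology to show, for a wide class of fillable manifolds, that such a loop cannot be contracted through positive loops. This also follows, with no filling, from the systolic inequality of Albers--Fuchs--Merry \cite{AFM}. On the round sphere, Eliashberg--Kim--Polterovich \cite[Theorem 1.11]{EKP} proved that every contraction crosses a ``mountain pass'' of height at least $1$. In this paper we ask how far this rigidity extends. The answer is that a single number governs it, for all paths and all families of paths.

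\subsection{Flexibility above a threshold}

Call a positive path \emph{flexible} if, for every $T$, it is positively homotopic to a path whose Hamiltonian is greater than $T$. This notion does not depend on $\alpha$. Define
\[ \mu(\alpha):=\inf\{D>0 \mid \rho^D\text{ is flexible}\}\in[0,\infty]. \]
For $D>0$, consider the following $h$-principle with loss $D$.

\begin{itemize}
\item[$(\mathrm H_D)$] Let $c\in\R$, let $\{\phi^k\}_{k\in K}$ be a family of paths over a compact Hausdorff space, and let $K_0\subset K$ be closed, possibly empty. If the Hamiltonian of $\phi^k$ is greater than $c+D$ for $k\in K_0$, then the family is homotopic, relative to $K_0$, to one all of whose Hamiltonians are greater than $c$.
\end{itemize}
The end point $\phi^k_1$ may depend on $k$. The loss is not allowed to depend on the family or on $K$.

\begin{Th}\label{thm:h}
The manifold $M$ is non-orderable if and only if $\mu(\alpha)<\infty$. The property $(\mathrm H_D)$ holds for every $D>\mu(\alpha)$ and fails for every $0<D<\mu(\alpha)$.
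\end{Th}

\begin{Cor}\label{cor:class}
Let $M$ be non-orderable. Every homotopy class of paths contains exactly one positive homotopy class of flexible paths, and every path with Hamiltonian greater than $\mu(\alpha)$ is flexible. In particular, two such paths are positively homotopic if and only if they are homotopic.
\end{Cor}

The corresponding question for positive paths of symplectic matrices goes back to Lalonde--McDuff \cite{LM}. Example~\ref{ex:hopf} shows that ``greater than'' cannot be weakened to ``at least'' in Corollary~\ref{cor:class}.

\subsection{The mountain pass}

Following \cite{EKP}, the \emph{height} of a contractible positive loop $\theta$ is
\[ \mu(\theta):=\inf\Big(-\min_{\sigma,t,x}h^\sigma_t(x)\Big). \]
The infimum runs over all smooth homotopies of loops from the constant loop to $\theta$, and $h^\sigma$ denotes their Hamiltonians. One might expect the height to grow with the complexity of $\theta$. It does not.

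\begin{Th}\label{thm:pass}
Every contractible positive loop $\theta$ satisfies $\mu(\theta)=\mu(\alpha)$.
\end{Th}

The number $\mu(\alpha)$ behaves like a capacity. It is invariant under co-orientation preserving contactomorphisms, and $\mu(c\alpha)=c\mu(\alpha)$ for constants $c>0$. By Lemma~\ref{lem:absorb}(1), $\mu(f\alpha)\geq\mu(\alpha)$ for functions $f\geq1$. The next theorem bounds $\mu$ from below and computes it in some cases.

\begin{Th}\label{thm:values}
\begin{enumerate}
\item If $M$ bounds a Liouville domain, then $\mu(\alpha)$ is at least the minimal period of a closed Reeb orbit of $\alpha$.
\item If $M$ is overtwisted, then $\mu(\alpha)>0$.
\item Let $X\subset\C^n$ be a compact smooth star-shaped domain with
\[\{\pi|z|^2\leq c\}\subset X\subset\{\pi|z_1|^2\leq c\}.\]
Then the contact form $\frac12\sum(x_jdy_j-y_jdx_j)$ on $\partial X$ has $\mu=c$.
\end{enumerate}
\end{Th}

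A non-orderable overtwisted sphere was constructed by Hedicke \cite{He}, so (2) is not vacuous. For the round ball, (3) is the value found in \cite{EKP}, where the infimum is taken over all loops at once. By Theorem~\ref{thm:pass}, it is the height of each individual loop.

\subsection{Contact fibrations}

Let $E\to\Sigma$ be a bundle over a closed connected oriented surface, with fibre $M$ and structure group the co-orientation preserving contactomorphisms. A co-oriented contact structure $\eta$ on $E$ is \emph{compatible} if it induces $\xi$ on every fibre and induces the natural orientation of $E$. These are the fat contact connections of Lerman \cite{Le}; see also \cite{Pr}. For circle bundles, their existence is obstructed by a Milnor--Wood inequality \cite{Gi}.

Let $\D(D)\subset\C$ be the closed disc of area $D$, with coordinates $s=\pi|z|^2$ and $t=\arg z/2\pi$. An \emph{$\alpha$-tube of size $D$} in $(E,\eta)$ is a bundle embedding $j:M\times\D(D)\to E$, covering an orientation preserving embedding of the disc, such that
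\[ j^*\eta=\ker(\alpha+s\,dt). \]
Here $\alpha$ may be any contact form for $\xi$. The tube is \emph{large} if $D>\mu(\alpha)$. For compatible structures, a large tube plays the role of an overtwisted disc.

\begin{Th}\label{thm:fib}
Let $M$ be non-orderable and let $E\to\Sigma$ be as above.
\begin{enumerate}
\item There is a compatible contact structure on $E$ with a large tube.
\item Any two compatible contact structures with large tubes are homotopic through compatible contact structures. In particular, they are isotopic.
\item Every family of compatible contact structures over a sphere $S^l$, all sharing one large tube, extends to a family of compatible contact structures over the ball $B^{l+1}$.
\end{enumerate}
\end{Th}

Unlike an overtwisted disc, a large tube is consistent with fillability; see Example~\ref{ex:bundle}.

\begin{Rem}
The closest earlier work is by Hern\'andez-Corbato and Mart\'inez-Aguinaga \cite{HM}. They filter the loop space of a non-orderable manifold by a measure of positivity, and show that its homotopy groups are subgroups of those of the space of positive loops. They also note that the inclusion of positive loops need not be injective on homotopy groups. Theorem~\ref{thm:h} gives the optimal uniform bound on this failure. The device of multiplying by iterates of a positive loop appears in \cite{EKP,UZ,HM}, and Lemma~\ref{lem:absorb}(2) is a version for paths of the iterated squeezing in \cite[Section 1.7]{EKP}. The gauge transformations in Lemma~\ref{lem:fill} come from the correspondence between paths and domains in \cite{EP,EKP}.
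\end{Rem}

\begin{Rem}
Two natural goals are not reached here. First, our bounds on Hamiltonians are one-sided. They do not answer the question of Hedicke--Shelukhin \cite{HS} whether a non-orderable manifold can have unbounded contact Hofer norm. Second, we do not prove that $\mu(\alpha)>0$ when $M$ is tight but not Liouville fillable.
\end{Rem}

\section{Proofs of Theorems \ref{thm:h}, \ref{thm:pass}, and \ref{thm:fib}}

The proofs in this section rely on lemmas from Section~\ref{sec:lemmas}. For a contactomorphism $f$ with $f^*\alpha=e^g\alpha$, put $f_*h=(e^gh)\circ f^{-1}$. Products of paths are taken pointwise in $t$, and
\begin{equation}\label{eq:prod}
h^{\phi\psi}_t=h^\phi_t+(\phi_t)_*h^\psi_t .
\end{equation}
We also use the quantity
\[ m(\phi):=\int_0^1\min_M h^\phi_t\,dt. \]
It is unchanged by non-decreasing reparametrizations. By \eqref{eq:prod}, we have $m(\rho^D\phi)=D+m(\phi)$, and $m(\phi\psi)\geq m(\phi)$ whenever $h^\psi\geq0$.

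\subsection{Proof of Theorem \ref{thm:h}}

We begin with an observation. Suppose that a positive path $\theta$ with $\theta_1=\id$ is joined to the constant path by a homotopy $\theta^\sigma$ whose Hamiltonians are greater than $-D$. Then $\rho^D\theta^\sigma$ is a positive homotopy from $\rho^D$ to a path with Hamiltonian greater than $D$. By Lemma~\ref{lem:absorb}(2),
\begin{equation}\label{eq:obs}
\mu(\alpha)\leq D.
\end{equation}
In particular, $\mu(\alpha)<\infty$ if $M$ is non-orderable.

Conversely, if $\rho^D$ is flexible, it is homotopic to a path $\phi$ with Hamiltonian greater than $D$. Then $\rho^{-D}\phi$ is positive, closed and null-homotopic. Reparametrizing it to be stationary near $t=0,1$ gives a non-constant non-negative contractible loop. So $M$ is non-orderable by \cite[Proposition 2.1.B]{EP}.

\medskip

Now let $D>\mu(\alpha)$. By Lemma~\ref{lem:absorb}(1), $\rho^D$ is flexible. We prove $(\mathrm H_D)$. After multiplying the family on the left by $\rho^{-c}$, we may assume $c=0$. Put $\psi^k=\rho^{-D}\phi^k$. This path is positive for $k\in K_0$, hence for $k$ in an open set $O\supset K_0$. Choose a positive homotopy $\{a^\sigma\}_{\sigma\in[0,1]}$ with $a^0=\rho^D$ and
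\begin{equation}\label{eq:big}
m(a^1)+m(\psi^k)>0\quad\text{for all }k\in K.
\end{equation}
Let $u,v:[0,1]\to[0,1]$ be smooth non-decreasing surjections with $u=0$ on $[0,\frac12]$ and $v=1$ on $[\frac12,1]$. Write $u_\tau(t)=(1-\tau)t+\tau u(t)$, and define $v_\tau$ in the same way. Set
\[
\Phi^{k,\tau}_t=
\begin{cases}
\rho^D_{u_\tau(t)}\circ\psi^k_{v_\tau(t)}, & 0\leq\tau\leq1,\\[2pt]
a^{\tau-1}_{u(t)}\circ\psi^k_{v(t)}, & 1\leq\tau\leq2.
\end{cases}
\]
For each $k$, this is a homotopy starting at $\phi^k$. For $\tau\leq1$ we have $m(\Phi^{k,\tau})=D+m(\psi^k)$, because the Reeb flow preserves $\alpha$. For $\tau\geq1$, the right factor finishes moving before the left factor starts. Hence no conformal factor appears in the Hamiltonian, and
\[ m(\Phi^{k,\tau})=m(a^{\tau-1})+m(\psi^k). \]
Thus $m(\Phi^{k,\tau})>0$ for all $\tau$ if $k\in O$. By \eqref{eq:big}, $m(\Phi^{k,2})>0$ for all $k$.

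Choose a continuous function $\tau:K\to[0,2]$ equal to $0$ on $K_0$ and to $2$ outside $O$. The family $\Phi^{k,\tau(k)}$ is homotopic to $\phi^k$ relative to $K_0$, and $m>0$ on all its members. Lemma~\ref{lem:normal} deforms it, relative to $K_0$, to a family of positive paths. This proves $(\mathrm H_D)$.

\medskip

Finally, suppose that $(\mathrm H_D)$ holds for some $D>0$. Apply it to the constant path with $K_0=\emptyset$ and $c=0$. We obtain a positive path $\theta$ homotopic to the constant path. Apply it again to this homotopy, with $K=[0,1]$, $K_0=\{0,1\}$ and $c=-D-\ep$. The new homotopy has Hamiltonians greater than $-D-\ep$, so \eqref{eq:obs} gives $\mu(\alpha)\leq D+\ep$. Since $\ep>0$ is arbitrary, $\mu(\alpha)\leq D$. \qed

\begin{proof}[Proof of Corollary \ref{cor:class}]
A path with Hamiltonian greater than $\mu(\alpha)$ has Hamiltonian at least $D$ for some $D>\mu(\alpha)$. It is therefore flexible, by Lemma~\ref{lem:absorb}(1). Every homotopy class contains such a path, by $(\mathrm H_D)$ with $K_0=\emptyset$. Given two homotopic flexible paths, deform both positively until their Hamiltonians exceed $D$. Then apply $(\mathrm H_D)$, with $c=0$, to a homotopy between them.
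\end{proof}

\begin{Rem}
For $D>\mu(\alpha)$, the property $(\mathrm H_D)$ also holds for isotopies of closed Legendrian embeddings in $M$, with the Hamiltonian replaced by the value of $\alpha$ on the velocity. Indeed, a compact family of Legendrian isotopies extends to a family of contact isotopies. The lower bound over $K_0$ can be kept by interpolating the extended Hamiltonians with a large constant away from the moving Legendrian. Theorem~\ref{thm:h} then applies to the extension.
\end{Rem}

\subsection{Proof of Theorem \ref{thm:pass}}

The inequality $\mu(\alpha)\leq\mu(\theta)$ is \eqref{eq:obs}. For the opposite one, let $D>\mu(\alpha)$ and $\ep>0$. By $(\mathrm H_D)$, there is a homotopy $\vartheta^\sigma$ of closed paths from the constant path to $\theta$, with Hamiltonians greater than $-D-\ep$. These paths need not close up smoothly at $t=0$.

Choose a smooth surjection $b:[0,1]\to[0,1]$, constant near $0$ and near $1$, with $0\leq b'\leq1+\ep$. The paths $t\mapsto\vartheta^\sigma_{b(t)}$ are loops, and their Hamiltonians are greater than $-(1+\ep)(D+\ep)$. The last of them is joined to $\theta$ by the non-negative loops $t\mapsto\theta_{(1-\sigma)b(t)+\sigma t}$. The strict lower bound is an open condition, so the combined homotopy can be made smooth in $\sigma$. Letting $\ep\to0$ and $D\to\mu(\alpha)$ gives $\mu(\theta)\leq\mu(\alpha)$. \qed

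\subsection{Proof of Theorem \ref{thm:fib}}

Fix a bundle embedding $M\times\D(D)\subset E$ with $D>\mu(\alpha)$. Fix also a smooth family of contact forms on the fibres of $E$, equal to $\alpha$ over $\D(D)$. Let $\mathcal A$ be the set of $1$-forms on $E$ that restrict to these forms on the fibres and equal $\alpha+s\,dt$ over $\D(D)$. The set $\mathcal A$ is convex and non-empty. Compatible contact structures with the given tube correspond to the forms $\Theta\in\mathcal A$ with $\Theta\wedge d\Theta^n>0$.

Let $\{\Theta^k\}_{k\in K}$ be a compact family in $\mathcal A$ that satisfies this inequality for $k$ in a closed set $K_0$, hence in an open set $O\supset K_0$. We construct compatible contact structures $\eta^k$, $k\in K$, with $\eta^k=\ker\Theta^k$ for $k\in K_0$.

Choose $D_1\in(\mu(\alpha),D)$ and put $\Sigma'=\Sigma\setminus\operatorname{int}\D(D_1)$. Let $\beta$ be a $1$-form on $\Sigma'$, pulled back to $E$, and write $\Theta_\lambda=\Theta+\lambda\beta$. Since $\Sigma'$ is a surface,
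\begin{equation}\label{eq:vol}
\Theta_\lambda\wedge d\Theta_\lambda^n=\Theta\wedge d\Theta^n+\lambda\big(n\,\Theta\wedge d\Theta^{n-1}\wedge d\beta+\beta\wedge d\Theta^n\big).
\end{equation}
The first term in the bracket depends only on $d\beta$ and on the restriction of $\Theta$ to the fibres. It is positive wherever $d\beta$ is. The second term vanishes over $\D(D)$. Elsewhere it is bounded by a constant times $|\beta|$, uniformly for $\Theta=\Theta^k$, $k\in K$. By Lemma~\ref{lem:beta}, we can therefore choose $\beta$ so that the bracket is positive over $\Sigma'$ for all $k$, and so that $\beta=(s-\kappa)\,dt$ near $\partial\D(D_1)$ for some constant $\kappa$.

It follows that $\Theta^k_\lambda$ is a positive contact form over $\Sigma'$ in two cases: for $k\in O$ and every $\lambda\geq0$, and for every $k$ and one sufficiently large $\lambda=\lambda_0$. Near $\partial\D(D_1)$,
\[ \Theta^k_{\tau\lambda_0}=\alpha+w_\tau(s)\,dt,\qquad w_\tau(s)=s+\tau\lambda_0(s-\kappa),\qquad\tau\in[0,1]. \]
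We have $w_\tau'>0$ and $w_0(s)=s$, although $w_\tau(D_1)$ may be very negative. Lemma~\ref{lem:fill} provides compatible contact structures $\eta_\tau$ over $\D(D_1)$ with these boundary germs, such that $\eta_0$ is standard and $\eta_1$ has a large tube. Choose a continuous function $\tau:K\to[0,1]$ equal to $0$ on $K_0$ and to $1$ outside $O$. Define $\eta^k$ to be $\ker\Theta^k_{\tau(k)\lambda_0}$ over $\Sigma'$ and $\eta_{\tau(k)}$ over $\D(D_1)$. This is the required family.

Taking $K$ to be a point and $K_0=O=\emptyset$ proves (1). For (3), extend the given family over $K=B^{l+1}$ inside the convex set $\mathcal A$, and take $K_0=S^l$.

\medskip

It remains to prove (2). For $i=0,1$, let $\zeta_i$ be a compatible structure with a large $\alpha_i$-tube $j_i$ of size $D^{(i)}$. We identify discs of different sizes by rescaling. Any two orientation preserving embeddings of a disc in $\Sigma$ are isotopic, and a family of contactomorphisms over a disc is homotopic to a constant family. Hence $j_1$ is isotopic, through bundle embeddings, to $j_0\circ(f\times\id)$ for some contactomorphism $f$ of $M$.

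Apply Lemma~\ref{lem:fill} inside $j_1$, with $w_\tau(s)=s$. It deforms $\zeta_1$, through compatible structures, until the restriction of $j_1$ to a concentric disc is an $f^*\alpha_0$-tube of size $D^{(0)}$. This embedding is still isotopic to $j_0\circ(f\times\id)$. Cutting off the generating vector field by a function on $\Sigma$ extends the isotopy to an isotopy of bundle automorphisms of $E$. We push the structure forward by this isotopy. The result has $j_0$ as an $\alpha_0$-tube, so (3) with $l=0$ joins it to $\zeta_0$. The last assertion of (2) is Gray's theorem. \qed

\section{Proof of Theorem \ref{thm:values} and examples}

\subsection{Proof of Theorem \ref{thm:values}}

\noindent(1) Let $M=\partial W$. We use the contact Floer homology ${\rm HF}_*(h)$ of \cite{MU}, which is defined when the time-one map of $h$ has no fixed points. Such $h$ is called admissible. We need two results.
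\begin{itemize}
\item Let $h^\sigma$ be a smooth family of admissible Hamiltonians, with $h^0$ positive and autonomous and $h^0\leq h^\sigma$ for all $\sigma$. Then the continuation map ${\rm HF}_*(h^0)\to{\rm HF}_*(h^1)$ is an isomorphism \cite[Theorem 1.3]{UZ}.
\item If the symplectic homology ${\rm SH}_*(W)=\varinjlim_T{\rm HF}_*(T)$ is non-zero, then $M$ is orderable \cite{CCD}; see also \cite{AM}.
\end{itemize}
The sign convention for flows in \cite{UZ} is opposite to ours. Replacing $h_t$ by $h_{1-t}$ passes from one to the other, inverts the time-one map, and preserves inequalities. We do this without further mention.

Suppose that $\rho^D$ is flexible for some $D$ below the minimal period. Let $T>D$ be an admissible constant. Take a smooth positive homotopy from $\rho^D$ to a path with Hamiltonian $h^1>T$. All its paths end at $R_D$, so their Hamiltonians are admissible. Let $\ep>0$ be a lower bound for these Hamiltonians, and precede the homotopy by the constants from $\ep$ to $D$. By the first result, both ${\rm HF}_*(\ep)\to{\rm HF}_*(D)$ and the composition
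\[ {\rm HF}_*(\ep)\to{\rm HF}_*(D)\to{\rm HF}_*(T)\to{\rm HF}_*(h^1) \]
are isomorphisms. Thus ${\rm HF}_*(D)\to{\rm HF}_*(T)$ is injective for every admissible $T>D$. Since ${\rm HF}_*(D)\cong{\rm H}_{*+n}(W,\partial W)\neq0$, we get ${\rm SH}_*(W)\neq0$. So $M$ is orderable, and this contradicts Theorem~\ref{thm:h}.

\medskip

\noindent(2) Give $M\times\D(D)$ the contact structure $\ker(\alpha+s\,dt)$. If $M$ is overtwisted, this manifold is overtwisted for large $D$ \cite[Theorem 3.2]{CMP} and tight for small $D$ \cite{HMP}.

Let $D>\mu(\alpha)$. Lemma~\ref{lem:fill}, with $w_\tau(s)=s$, deforms the structure on $M\times\D(D)$, relative to a neighbourhood of the boundary, to one that contains an $\alpha$-tube of any prescribed size. By Gray's theorem, $M\times\D(D')$ embeds in $M\times\D(D)$ for every $D'$. Hence $M\times\D(D)$ is overtwisted. This fails for small $D$, so $\mu(\alpha)>0$.

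\medskip

\noindent(3) On the unit sphere, let $\alpha_0=\frac1{2\pi}\sum(x_jdy_j-y_jdx_j)$, whose Reeb flow is $z\mapsto e^{2\pi it}z$. We compute all Hamiltonians with respect to $\alpha_0$. Radial projection identifies the form on $\partial X$ with $\alpha_0/H$, for a positive function $H$. The hypothesis on $X$ reads
\[ |z_1|^2/c\leq H\leq1/c. \]
Monotonicity and (1) give $\mu(\alpha_0/H)\geq c\,\mu(\alpha_0)\geq c$.

For the upper bound, let $e$ be the loop that rotates $z_1$ once. Its Hamiltonian is $|z_1|^2$. If $D>c$, then $DH\geq\ep+|z_1|^2$ for some $\ep>0$. The left side generates the Reeb path of $\alpha_0/H$ of length $D$, and the right side generates $\rho^\ep e$. By Lemma~\ref{lem:absorb}(1), it suffices to show that $\rho^\ep e$ is flexible.

As in \cite{EKP}, we use the M\"obius transformations
\[ b_u(z)=\frac{(z_1\cosh u+\sinh u,\ z_2,\dots,z_n)}{z_1\sinh u+\cosh u},\qquad u\geq0. \]
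They satisfy $b_u^*\alpha_0=|z_1\sinh u+\cosh u|^{-2}\alpha_0$. Hence the loop $e^{(u)}=b_u^{-1}\,e\,b_u$ has Hamiltonian
\[ q_u=|z_1\cosh u+\sinh u|^2\geq0. \]
As $u\to\infty$, the function $q_u$ tends to infinity uniformly on compact subsets of the complement of $p=(-1,0,\dots,0)$.

Given $T>0$, take the closed paths $\ell^\sigma$ provided by Lemma~\ref{lem:point} for $p$, $\ep$ and $T$, and write $\ell=\ell^1$. Deform $\rho^\ep e$ first through the paths $\rho^\ep\ell^\sigma e$ and then through the paths $\rho^\ep\ell e^{(u)}$. Since $q_u\geq0$, we have $m>0$ along the whole deformation. By \eqref{eq:prod}, the Hamiltonian of $\ell e^{(u)}$ at the point $\ell_t(x)$ is
\[ \alpha_0(\dot\ell_t(x))+e^{g_t(x)}q_u(x),\qquad\text{where }\ell_t^*\alpha_0=e^{g_t}\alpha_0. \]
Outside any neighbourhood of $p$, this tends uniformly to infinity. Near $p$, it is bounded below by its first term. Therefore
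\[ \liminf_{u\to\infty}m(\ell e^{(u)})\geq\int_0^1\alpha_0(\dot\ell_t(p))\,dt>T. \]
As $T$ is arbitrary, $\rho^\ep e$ is flexible by Lemma~\ref{lem:normal}. \qed

\subsection{Examples}

\begin{Ex}\label{ex:hopf}
On $(S^{2n-1},\alpha_0)$, consider the loop $z_j\mapsto e^{2\pi id_jt}z_j$, where the $d_j$ are positive integers. It is the Reeb path of length $1$ of $\alpha_0/H$, for $H=\sum d_j|z_j|^2$. By Theorem~\ref{thm:values}(3), $\mu(\alpha_0/H)=1/\max d_j$. So the loop is flexible if some $d_j\geq2$.

The Hopf loop $\rho^1$ is not flexible. Otherwise, take a positive homotopy from it to a path with Hamiltonian greater than $1$, and multiply it on the left by $\rho^{-\ep}$. For small $\ep$ the homotopy stays positive, and Lemma~\ref{lem:absorb}(2) gives $\mu(\alpha_0)\leq1-\ep$, which is false. Hence the Hopf loop, whose Hamiltonian equals $\mu(\alpha_0)$, is not positively homotopic to the flexible paths in its homotopy class.
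\end{Ex}

\begin{Ex}\label{ex:bundle}
Let $\omega$ be an area form on $\Sigma$ of total area $1$. Let $L_1,\dots,L_n$ be Hermitian line bundles of degrees $-d_j<0$, with connections whose curvatures are constant multiples of $\omega$. The unit sphere bundle $E$ of $\bigoplus L_j$ has a compatible contact structure, which is strongly filled by the disc bundle. Over a disc of area $A<1$, this structure is $\ker(\alpha_0+sH\,dt)$ with $H=\sum d_j|z_j|^2$. So it contains an $(\alpha_0/H)$-tube of size $A$. If some $d_j\geq2$ and $A>\frac12$, the tube is large. By Theorem~\ref{thm:fib}, every compatible contact structure on $E$ with a large tube is then isotopic to this one, and is in particular strongly fillable.
\end{Ex}

\section{Technical lemmas}\label{sec:lemmas}

The first lemma passes from bounds on $m$ to pointwise bounds. It is a parametric form of an argument used in \cite{HS}.

\begin{Lemma}\label{lem:normal}
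Let $\{\phi^k\}_{k\in K}$ be a compact family of paths with $m(\phi^k)>c$ for all $k$. Suppose that the Hamiltonian of $\phi^k$ is greater than $c$ for $k$ in a closed set $K_0$. Then the family is homotopic, relative to $K_0$ and without changing $m$, to a family with Hamiltonians greater than $c$.

Consequently, a positive path is flexible if it is homotopic, through paths with $m>0$, to paths with arbitrarily large $m$.
\end{Lemma}

\begin{proof}
Let $u:[0,1]\to\R$ be smooth with $u(0)=u(1)=0$. The Hamiltonian of $R_{u(t)}\circ\phi^k_t$ has minimum $u'(t)+\min h^k_t$ at time $t$. Consider the condition
\begin{equation}\label{eq:u}
u'(t)+\min_Mh^k_t>c\quad\text{for all }t.
\end{equation}
It is convex in $u$ and open in $k$, and $u=0$ satisfies it for $k\in K_0$. It has a solution for every $k$: choose a smooth function $v$ with $v(t)<\min h^k_t$ and $\int_0^1v>c$, and put $u'=\int_0^1v-v$. A partition of unity gives solutions $u^k$ that depend continuously on $k$ and vanish for $k\in K_0$. The required homotopy is $R_{\sigma u^k(t)}\circ\phi^k_t$, $\sigma\in[0,1]$.

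For the last assertion, suppose that a homotopy with $m>0$ ends at a path with $m>T>0$. By the first part, we can prolong it to end at a path with Hamiltonian greater than $T$. Now apply the first part to the whole homotopy, with $c=0$ and $K_0$ its two ends.
\end{proof}

The next lemma shows that a Reeb path which can absorb one positive loop can absorb arbitrarily many.

\begin{Lemma}\label{lem:absorb}
\begin{enumerate}
\item If $\phi$ is flexible and $h^\psi\geq h^\phi$, then $\psi$ is flexible.
\item If $\rho^D$, $D>0$, is positively homotopic to a path with Hamiltonian greater than $D$, then $\rho^D$ is flexible.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) By \eqref{eq:prod}, $\psi=\phi\chi$ with $h^\chi\geq0$. If $\phi^\sigma$ is a positive homotopy starting at $\phi$, then $\phi^\sigma\chi$ is a homotopy starting at $\psi$, and its Hamiltonians are at least those of $\phi^\sigma$.

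(2) The given path has the form $\rho^D\theta$, where $\theta$ is positive and $\theta_1=\id$. Multiplying the positive homotopy on the right by the $j$-th power of $\theta$ gives a positive homotopy from $\rho^D\theta^j$ to $\rho^D\theta^{j+1}$. So $\rho^D$ is positively homotopic to $\rho^D\theta^N$ for every $N$.

Choose smooth non-decreasing surjections $b_j:[0,1]\to[0,1]$, $1\leq j\leq N$, such that $b_j$ is locally constant outside $[\frac{j-1}N,\frac jN]$. The paths
\[ t\mapsto\prod_{j=1}^N\theta_{(1-\sigma)t+\sigma b_j(t)},\qquad\sigma\in[0,1], \]
are non-negative and start from $\theta^N$. For $\sigma=1$, at each time all factors but at most one equal the identity. The last path therefore has $m=Nm(\theta)$. Hence $\rho^D$ is positively homotopic to a path with $m=D+Nm(\theta)$. Since $m(\theta)>0$, Lemma~\ref{lem:normal} applies.
\end{proof}

The following lemma moves one point arbitrarily far in the positive direction, at an arbitrarily small cost. It uses the contraction trick of \cite{HS}. Loops that are positive along a subset are studied in \cite{Ul}.

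\begin{Lemma}\label{lem:point}
Let $p\in M$ and $\ep,T>0$. There is a homotopy $\{\ell^\sigma\}_{\sigma\in[0,1]}$ starting at the constant path, with $m(\ell^\sigma)>-\ep$ for all $\sigma$ and
\[ \int_0^1\alpha(\dot\ell^1_t(p))\,dt>T. \]
\end{Lemma}

\begin{proof}
Take coordinates $(z,w)\in\R\times\C^{n-1}$ centred at $p$, in which $\alpha=dz+\frac12\sum(x_jdy_j-y_jdx_j)$. The dilations $\delta_r(z,w)=(r^2z,rw)$ multiply $\alpha$ by $r^2$, and the flow $\delta_{e^{-u}}$ has Hamiltonian $-2z$. Let $Q=\{|z|\leq1,\ |w|\leq1\}$. Fix $r>0$ such that $\delta_{2r}Q$ lies in the chart and $9r^2<\ep$.

Let $\chi$ be a function with values in $[0,1]$, equal to $1$ near $Q$ and supported in $\delta_2Q$. Let $\kappa_u$, $u\geq0$, be the isotopy with Hamiltonian
\[ K_u=-2z\cdot\chi\circ\delta_{re^{-u}}^{-1}. \]
Then $\kappa_u=\delta_{e^{-u}}$ on $\delta_rQ$, and $\int_0^\infty\max|K_u|\,du\leq4r^2$.

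Choose a positively transverse embedded circle $\gamma\subset\operatorname{int}\delta_rQ$ through $p$. A standard neighbourhood of $\gamma$ has a contact form for which $\gamma$ is a Reeb orbit. Cutting off the Hamiltonian of this Reeb flow gives a function $F\geq0$, supported in $\delta_rQ$ and positive on $\gamma$, whose flow $f_t$ preserves $\gamma$. Choose $S$ with $S\min_\gamma F>T+\ep$, and then $U$ with $Se^{-2U}\max F<r^2$.

For $S'\in[0,S]$, traverse the following four isotopies in turn:
\[ \{f_t\}_{0\leq t\leq S'},\quad \{\kappa_uf_{S'}\}_{0\leq u\leq U},\quad \{\kappa_Uf_{S'-t}\}_{0\leq t\leq S'},\quad \{\kappa_{U-u}\}_{0\leq u\leq U}. \]
Parametrize each by a quarter of $[0,1]$, stationary near its ends. The result is a closed path depending continuously on $S'$. The Hamiltonians of the four pieces are $F$, $K_u$, $-e^{-2U}F\circ\kappa_U^{-1}$ and $-K_{U-u}$. The first contributes $0$ to $m$, and the other three together contribute at least $-9r^2$.

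For $S'=0$, the path runs along $\kappa_u$ and back. It contracts to the constant path by decreasing $U$, with $m\geq-8r^2$. For $S'=S$, the integral of $\alpha$ along the trajectory of $p$ is at least $S\min_\gamma F-9r^2>T$.
\end{proof}

The last two lemmas were used in the proof of Theorem~\ref{thm:fib}. The first of them fills a disc with a compatible contact structure even when the holonomy along the boundary is very negative. Its proof uses Theorem~\ref{thm:pass}, which depends only on Lemmas~\ref{lem:normal} and~\ref{lem:absorb}.

\begin{Lemma}\label{lem:fill}
Let $D>\mu(\alpha)$. Let $\{w_\tau\}_{\tau\in[0,1]}$ be a smooth family of functions on $[0,D]$ with $w_\tau'>0$ and $w_0(s)=s$. Let $\alpha'$ be any contact form for $\xi$, and let $D'>0$. Then there is a continuous family of compatible contact structures $\eta_\tau$ on $M\times\D(D)$ such that:
\begin{enumerate}
\item $\eta_0=\ker(\alpha+s\,dt)$;
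\item $\eta_\tau=\ker(\alpha+w_\tau(s)\,dt)$ on a fixed collar of the boundary;
\item over a smaller concentric disc, $\eta_1$ is an $\alpha'$-tube of size $D'$, after rescaling the disc.
\end{enumerate}
\end{Lemma}

\begin{proof}
For a function $V$ of $(x,s,t)$, with $x\in M$, the form $\Theta=\alpha+V\,dt$ satisfies
\[ \Theta\wedge d\Theta^n=n\,\partial_sV\cdot\alpha\wedge d\alpha^{n-1}\wedge ds\wedge dt. \]
So it defines a compatible contact structure exactly where $\partial_sV>0$. Next, let $\theta$ be a loop with Hamiltonian $h$ and $\theta_t^*\alpha=e^{g_t}\alpha$. The bundle map $\Psi(x,s,t)=(\theta_t(x),s,t)$ satisfies
\begin{equation}\label{eq:gauge}
\Psi^*\ker\big(\alpha+w(s)\,dt\big)=\ker\Big(\alpha+e^{-g_t}\big(h_t\circ\theta_t+w(s)\big)\,dt\Big).
\end{equation}

Choose $D_0$ and $\delta>0$ with $\mu(\alpha)<D_0<D-2\delta$, and put $I=[D-2\delta,D]$. Choose $\tau_0\in(0,1)$ such that $w_\tau>D_0$ on $I$ for $\tau\leq\tau_0$. Write $\alpha=f\alpha'$, and fix $L$ with $D'/L<D-2\delta$.

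Let $\theta$ be a contractible positive loop. For every $N$, the loop $t\mapsto\theta_{Nt}$ is contractible and positive. By Theorem~\ref{thm:pass}, there is a smooth family of loops $\theta^\tau$, $\tau\in[0,1]$, with Hamiltonians $h^\tau>-D_0$, such that $\theta^0$ is constant and $\theta^\tau_t=\theta_{Nt}$ for $\tau\geq\tau_0$. Let $e^{g^\tau}$ be their conformal factors. For $s\in I$, put
\[ V_\tau=e^{-g^\tau_t}\big(h^\tau_t\circ\theta^\tau_t+w_\tau(s)\big),\qquad \nu(\tau)=\min_{x,\,s\in I,\,t}V_\tau/s. \]
Then $\partial_sV_\tau>0$, $V_0=s$ and $\nu(0)=1$. For $\tau\leq\tau_0$, we have $\nu(\tau)>0$ by the choice of $D_0$ and $\tau_0$. For $\tau\geq\tau_0$, the Hamiltonian $h^\tau$ is at least $N\min h^\theta$, while $g^\tau$ is bounded independently of $N$. We fix $N$ so large that $\nu(\tau)\geq L\max f$ for $\tau\geq\tau_0$.

Let $\zeta:[0,1]\to[0,1]$ be continuous, with $\zeta=0$ on $[0,\tau_0]$ and $\zeta(1)=1$. The function
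\[ \nu_\tau=(1-\zeta(\tau))\,\nu(\tau)+\zeta(\tau)\,Lf \]
on $M$ is positive, and $\nu_\tau s\leq V_\tau$ for $s\in I$. Let $\chi(s)$ be smooth and non-decreasing, equal to $0$ for $s\leq D-2\delta$ and to $1$ for $s\geq D-\delta$. Define
\[ \widehat V_\tau=(1-\chi)\,\nu_\tau s+\chi V_\tau. \]
The form $\alpha+\widehat V_\tau\,dt$ is smooth at the centre of the disc, and
\[ \partial_s\widehat V_\tau=(1-\chi)\nu_\tau+\chi\,\partial_sV_\tau+\chi'\,(V_\tau-\nu_\tau s)>0. \]
So its kernel is a compatible contact structure. Let $\eta_\tau$ be the image of this kernel under the bundle automorphism
\[ (x,s,t)\mapsto\big(\theta^{\chi(s)\tau}_t(x),s,t\big), \]
which is the identity for $s\leq D-2\delta$.

For $\tau=0$ the automorphism is the identity and $\widehat V_0=s$, which gives (1). For $s\geq D-\delta$, formula \eqref{eq:gauge} gives (2). For $s\leq D'/L$, we have
\[\eta_1=\ker(\alpha+Lfs\,dt)=\ker(\alpha'+Ls\,dt),\]
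which gives (3).
\end{proof}

\begin{Lemma}\label{lem:beta}
Let $\Sigma$ be a closed connected oriented Riemannian surface with an oriented embedded disc $\D(D)$. Let $0<D_1<D$ and $C>0$. There is a $1$-form $\beta$ on $\Sigma'=\Sigma\setminus\operatorname{int}\D(D_1)$ such that $d\beta>0$ everywhere, $|d\beta|\geq C|\beta|$ outside $\D(D)$, and $\beta=(s-\kappa)\,dt$ near $\partial\D(D_1)$ for some constant $\kappa$.
\end{Lemma}

\begin{proof}
Take a Morse function $f$ on $\Sigma$ whose critical points all lie in the interior of $\D(D_1)$. On $\Sigma'$, put $\beta_0=e^{Af}\,{*df}$. Then
\[ |\beta_0|=e^{Af}|df|,\qquad d\beta_0=e^{Af}\big(A\,df\wedge *df+d{*df}\big). \]
Since $df$ has no zeros on $\Sigma'$, for large $A$ we have $d\beta_0>0$ and $|d\beta_0|\geq C|\beta_0|$.

We modify $\beta_0$ on the annulus $D_1\leq s\leq D$. Let $\omega$ be a positive area form on it, equal to $d\beta_0$ near $s=D$ and to $ds\wedge dt$ near $s=D_1$. The form $\omega-d\beta_0$ has a primitive $\beta_1$ that vanishes near $s=D$. Near $s=D_1$, the form $\beta_0+\beta_1-s\,dt$ is closed, so it equals $-\kappa\,dt+dk$ for a constant $\kappa$ and a function $k$. Extend $k$ to $\Sigma'$ with support in the annulus, and set $\beta=\beta_0+\beta_1-dk$.
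\end{proof}

\end{document}
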